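\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hR}{\hat\R}
\newcommand{\HH}{{\bf H}}
\newcommand{\g}{\mathfrak g}
\newcommand{\q}{\mathfrak q}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\intr}{\mathrm{int}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sm}{\setminus}
\newcommand{\bd}{\partial}
\newcommand{\ep}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Failure of density for free and surface groups]
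{Failure of the density theorem for $4$-dimensional Kleinian free groups and surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every finitely generated $3$-dimensional Kleinian group is an algebraic limit of geometrically finite groups. We show that this fails in every dimension $n\ge4$, already for free groups and for closed orientable surface groups. We construct such groups in $\Isom(\HH^n)$ all of whose small discrete faithful deformations have infinitely many cusps. In particular, there is a finitely generated free Kleinian group in $SO_0(4,1)$ which is not a limit of Schottky groups, and a Kleinian surface group in $SO_0(4,1)$ which is not a limit of quasi-Fuchsian groups. The obstruction comes from screw parabolic transformations.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated {\it Kleinian group}, that is, a discrete group of isometries of the hyperbolic space $\HH^n$. For $n=3$, the density theorem says that the inclusion of $\Gamma$ is a limit of discrete faithful representations with geometrically finite image. Thus free Kleinian groups in $\PSL_2(\C)$ are limits of Schottky groups, and Kleinian closed surface groups are limits of quasi-Fuchsian groups. In this paper we show that both statements are false in dimension four.

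The density theorem was conjectured by Bers, Sullivan and Thurston. Minsky \cite{Mi} proved it for punctured torus groups. Further cases are due to Bromberg \cite{Br}, Brock--Bromberg \cite{BB} and Brock--Canary--Minsky \cite{BCM}, and the general case to Namazi--Souto \cite{NS} and Ohshika \cite{Oh}. It is a cornerstone of the description of $3$-dimensional deformation spaces.

Much less is known for $n\ge4$; see Kapovich \cite{Ka2} for a survey. Kapovich--Potyagailo \cite{KP} showed that Ahlfors' finiteness theorem fails, and Kapovich \cite{Ka1} found a finitely generated free group with infinitely many cusps in dimension four (see also \cite{Po,IMM}). Bowditch \cite{Bo2} showed that geometrical finiteness need not be open among type-preserving representations. Recently Ray \cite{Ra} and Dular \cite{Du} constructed free groups and surface groups without Cannon--Thurston maps in high dimensions. These results do not decide whether such groups can be approximated by geometrically finite ones. In higher rank Lie groups, quasi-isometric embeddings which are not limits of Anosov representations were found by Tsouvalas \cite{Ts}.

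Our starting point is the work of Araki and Ito \cite{AI} on the shape of the space of discrete free groups acting on $\hR^3$. A parabolic transformation is {\it pure} if it is conjugate to a translation, and {\it screw} otherwise. Araki and Ito studied punctured torus groups whose two distinguished parabolic elements are pure, and left open the role of screw parabolic transformations. We will see that these transformations change the basic structure of the space of free Kleinian groups. By a {\it cusp} we mean a conjugacy class of maximal parabolic subgroups.

\begin{thm}\label{main1}{\rm (Theorem \ref{free})}
Let $n\ge4$. For every sufficiently large $k$ there are a free Kleinian group $F\subset\Isom(\HH^n)$ of rank $k$ and a neighborhood $\mathcal U$ of the inclusion in $\Hom(F,\Isom(\HH^n))$ such that $\rho(F)$ has infinitely many cusps for every discrete faithful $\rho\in\mathcal U$. If $n$ is even, $F$ can be chosen orientation preserving.
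\end{thm}

\begin{thm}\label{main2}{\rm (Theorem \ref{surface})}
For every $n\ge4$ there is a Kleinian group in $\Isom(\HH^n)$ with the same property which is isomorphic to the fundamental group of a closed orientable surface. If $n$ is even, it can be chosen orientation preserving.
\end{thm}

A geometrically finite group has finitely many cusps \cite{Bo1}. Hence these groups are not algebraic limits of geometrically finite groups, and in particular not of convex cocompact ones. We know of no earlier example of this kind for free groups or surface groups in a Lie group of rank one.

We now explain the proof. To a pure parabolic element $p$ and a deformation $\rho$ we attach a vector $y_p$ which measures how far $\rho(p)$ is from being pure parabolic. We construct three groups.
\begin{itemize}
\item A {\it trap} is a free group $E*\la g\ra$ in which discreteness forces $|y_g|\le C\max|y_p|$, for finitely many $p\in E$. It uses the fact that certain screw parabolic transformations lie on a smooth wall bounding an open set of elliptic transformations.
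\item An {\it amplifier} is a free group with a basis element $c$ such that $|y_c|\le\ep\max|y_q|$, for finitely many other elements $q$. Here $\ep$ is as small as we like.
\item A {\it replication} of $E$ is a finitely generated free group containing infinitely many copies of $E$. By the Noetherian property, a bounded number of the vectors $y_p$ controls arbitrarily many traps.
\end{itemize}
We then identify cusps so that the traps control the amplifiers, and the amplifiers control this bounded number of vectors. The group remains free and discrete, and the resulting cycle of inequalities forces all the $y_p$ to vanish.

Several ideas have earlier sources. Gluing fibered $3$-dimensional lattices inside a $4$-dimensional group goes back to \cite{KP,Ka1}, and lattices glued along cusps also appear in the Appendix of \cite{AI}. The trap is modeled on first order rigidity of tensegrity frameworks \cite{RW}. The amplifier is a quantitative form of the absence of Dehn filling deformations in dimensions at least four \cite{GR}.

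Our groups are geometrically infinite, and we do not estimate their rank or genus. We do not know whether density holds in rank two, or for orientation preserving groups in odd dimensions $n\ge5$.

The sections are arranged as follows. Section 2 contains combination lemmas and the definition of $y_p$. In Section 3 we describe rigid packings of balls, from which we build traps and amplifiers in Section 4. Section 5 is devoted to replication. Theorems \ref{main1} and \ref{main2} are proved in Sections 6 and 7.

\section{Preliminaries}

\subsection{Notations}
We fix $d=n-1\ge3$. Let $G=\Isom(\HH^{d+1})$ be the group of all M\"obius transformations of $\hR^d=\R^d\cup\{\infty\}$. We write $T_x$ for the translation by $x$, $T=T_{e_1}$, $J(x)=x/|x|^2$, and $J_B$ for the inversion in the boundary of a round ball $B$. A {\it packing} is a family of closed balls with disjoint interiors.

The group $G$ acts linearly on $V=\R^d\times\R^2$, preserving the form $|x|^2-ab$. The ball $B$ with center $x$ and radius $r$ corresponds to the unit vector $w_B=r^{-1}(x,1,|x|^2-r^2)$, and $J_B$ is the reflection in $w_B^\perp$. We regard the Lie algebra $\g$ as the space of skew endomorphisms of $V$, of alternating forms on $V$, or of conformal vector fields on $\R^d$. The last are polynomial of degree at most two. The adjoint action is written $\gamma\cdot X$. A {\it cocycle} satisfies $u(\gamma\gamma')=u(\gamma)+\gamma\cdot u(\gamma')$, and a {\it coboundary} has the form $\delta Y(\gamma)=Y-\gamma\cdot Y$.

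A set $U$ is {\it $(\Gamma,P)$-invariant} if $P$ preserves $U$ and $\gamma U\cap U=\emptyset$ for $\gamma\in\Gamma\sm P$. A {\it function group} is a finitely generated Kleinian group $\Gamma$ with a chosen invariant component $\Omega_0$ of its domain of discontinuity $\Omega(\Gamma)$.

\subsection{Clean parabolic elements}
A {\it frame} of a pure parabolic transformation $p$ is an orientation preserving $k\in G$ with $p=kTk^{-1}$. Put
$$U_R=\{x\in\R^d:x_2^2+\dots+x_d^2>R^2\}\cup\{\infty\}.$$

\begin{defn}
A pure parabolic element $p$ of a function group $\Gamma$ is {\it clean} if, for some $R$, the set $kU_R$ is $(\Gamma,\la p\ra)$-invariant and lies in $\Omega_0\cup\{k(\infty)\}$. We call such a set a {\it cusp region} of $p$.
\end{defn}

The notion of a clean element does not depend on the frame. A finitely generated subgroup of a function group is a function group, and the clean elements which it contains remain clean.

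\begin{lem}\label{deep}
Let $p\in\Gamma$ be clean. Let $C$ be either a compact subset of $\Omega(\Gamma)$, or a cusp region of a clean element whose fixed point is not $\Gamma$-equivalent to that of $p$. Then some cusp region of $p$ is disjoint from $\Gamma C$.
\end{lem}

\begin{proof}
Assume that $p=T$, with cusp region $U_R$. A round ball which is disjoint from its image under $T$ has diameter at most $1$.

In the first case, cover $C$ by finitely many balls $O$, each disjoint from its images under the elements of infinite order. A translate $\gamma O$ which meets $U_{R+1}$ lies in $U_R$, and any two such translates of $O$ differ by a power of $T$. So $\Gamma C$ misses $U_{R'}$ for large $R'$.

In the second case, $C$ is a union of closed balls through the fixed point $\xi$, and $\gamma C$ is disjoint from $T\gamma C$. Thus $\gamma C$ lies within distance $1$ of $\gamma\xi$. Since $\gamma\xi\notin U_R$, the set $\Gamma C$ misses $U_{R+1}$.
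\end{proof}

\subsection{Combinations}
The next two lemmas are instances of the Klein--Maskit combination theorems \cite{Mas}. We give proofs in order to keep track of clean elements and of $\Omega_0$.

\begin{lem}\label{comb}
\begin{enumerate}
\item Let $\Gamma,\Gamma'$ be function groups. After conjugating $\Gamma'$ by an orientation preserving map, they generate a function group isomorphic to $\Gamma*\Gamma'$.
\item Let $p,p'\in\Gamma$ be clean, with frames $k,k'$ and inequivalent fixed points. Let $s=k'T_xk^{-1}$, where $x\perp e_1$ and $|x|$ is sufficiently large. Then $\la\Gamma,s\ra$ is a function group isomorphic to the HNN-extension $\la\Gamma,s:sps^{-1}=p'\ra$.
\end{enumerate}
In both cases, clean elements remain clean.
\end{lem}

\begin{proof}
(1) Take closed balls $O\subset\Omega_0(\Gamma)$ and $O'\subset\Omega_0(\Gamma')$ disjoint from their nontrivial translates. Conjugate $\Gamma'$ so that their interiors cover $\hR^d$. By the ping-pong argument, every reduced word not in $\Gamma$ moves the connected set $\Omega_0(\Gamma)\sm\Gamma(\hR^d\sm\intr O')$ off itself. The same holds with the roles exchanged, and the two connected sets meet. By Lemma \ref{deep} they contain cusp regions, minus the fixed points, of all clean elements.

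(2) By Lemma \ref{deep}, choose $R$ such that $kU_{R-1}$ and $k'U_{R-1}$ are cusp regions with disjoint orbits. Put $U=kU_R$, $U'=k'U_R$, and let $|x|>2R$. Then $s$ maps the complement of $U$ into $U'$. Put
$$D=\hR^d\sm\Gamma(U\cup U'),\qquad U_0=U\cap s^{-1}U'.$$
By induction on $l\ge1$, a reduced word $\gamma_ls^{\pm1}\cdots s^{\pm1}\gamma_0$ maps $D\cup U_0$ into $\gamma_lU'$ if its leftmost exponent is $+1$, and into $\gamma_l(U\sm U_0)$ otherwise. So it moves $D\cup U_0$ off itself. By symmetry it moves $D\cup sU_0$ off itself. This gives discreteness and the isomorphism.

The translates of $U$ and $U'$ are locally finite in $\Omega_0$, and their boundaries in $\Omega_0$ are connected because $d\ge3$. So $D\cap\Omega_0$ is connected. The component of the new domain of discontinuity which contains it also contains $U_0$ and $sU_0$, minus the fixed points. Hence this component is invariant. Finally, $U_0$ contains a cusp region of $p$, and every clean element which is not conjugate to $p^{\pm1}$ or $p'^{\pm1}$ has a cusp region in $D$.
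\end{proof}

\begin{lem}\label{mirror}
Let $S$ be a torsion-free function group, and $\mathcal P$ an $S$-invariant packing of balls in $\Omega_0(S)$ with finitely many orbits. Let $W$ be generated by the $J_B$, $B\in\mathcal P$. Then $W\rtimes S$ is a function group isomorphic to $S*\Z_2*\dots*\Z_2$, with one factor $\la J_B\ra$ for each orbit.

Let $\sgn$ be the character which is $1$ on $S$ and $-1$ on every $J_B$. In its kernel $W^+\rtimes S$, the clean elements of $S$ are clean, and so is $J_BJ_{B'}$ whenever $B,B'\in\mathcal P$ are tangent.
\end{lem}

\begin{proof}
The packing is locally finite in $\Omega_0(S)$ and $S$ permutes it freely. Let $D$ be the complement of its union. Every nontrivial reduced word in the $J_B$ moves $D$ off itself, which gives discreteness and the isomorphism. The set $D\cap\Omega_0(S)$ is connected since $d\ge3$. Its translates are joined across the spheres $\bd B$, away from the points of tangency, so there is an invariant component. Clean elements of $S$ have cusp regions in $D$ by Lemma \ref{deep}.

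Now move the point $B\cap B'$ to $\infty$. Outside a bounded set, the slab between $B$ and $B'$ lies in $D$ and is disjoint from its nontrivial $S$-translates. The images of this part of the slab under $\la J_B,J_{B'}\ra$ cover the complement of a cylinder. Hence $J_BJ_{B'}$ is clean.
\end{proof}

\subsection{Deviation from a pure parabolic transformation}
Put $\q=\g/(1-T)\cdot\g$, with the maximum norm in a fixed basis. In terms of vector fields $(1-T)\cdot\g=\bd_1\g$, and this space contains the constant fields. Therefore
\begin{equation}\label{affine}
\text{the action of $T_x$ on $\q$ is an affine function of $x$.}
\end{equation}
The conjugacy class of $T$ is an analytic submanifold of $G$. Fix an analytic germ $y:(G,T)\to(\q,0)$ whose zero set is this class, with $y(e^XT)=[X]+O(|X|^2)$. Conjugation preserves the zero set. So if $z$ commutes with $T$, then
\begin{equation}\label{conj}
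y(z'\gamma z'^{-1})=z\cdot y(\gamma)+o(|y(\gamma)|)\quad\text{as }(z',\gamma)\to(z,T).
\end{equation}

Let $p\in\Gamma$ be pure parabolic with frame $k$. For a representation $\rho$ near the inclusion, and for a cocycle $u$, we define
$$y_p(\rho)=y(k^{-1}\rho(p)k),\qquad y_p(u)=[k^{-1}\cdot u(p)].$$
We say that $\Gamma$ is {\it rigid relative to} a set $\Pi$ of pure parabolic elements if every cocycle with $y_p(u)=0$ for all $p\in\Pi$ is a coboundary.

\begin{lem}\label{slice}
Let $\Gamma$ be free of finite rank and rigid relative to a finite set $\Pi$. Then every $\rho$ near the inclusion is conjugate, by an element near the identity, to a representation given on a fixed basis by $\gamma\mapsto e^{u(\gamma)}\gamma$, where $u$ is a cocycle with $|u|\le C\max_{p\in\Pi}|y_p(\rho)|$. Moreover $y_q(\rho)=y_q(u)+o(|u|)$ for each fixed pure parabolic $q\in\Gamma$.
\end{lem}

\begin{proof}
By the implicit function theorem we can conjugate $\rho$ so that $u$ lies in a fixed complement of the coboundaries. On this complement the map $(y_p)_{p\in\Pi}$ is an immersion. Now use \eqref{conj} with $z=1$.
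\end{proof}

\section{Rigid packings}

Call $x\in\Z^d$ {\it even} or {\it odd} according to the sum of its coordinates. Place a ball of radius $1/\sqrt2$ at each even point, and a ball of radius $1-1/\sqrt2$ at each odd point. This is a packing. Two even balls are tangent when their centers differ by a {\it root} $\pm e_i\pm e_j$, $i\ne j$. An even and an odd ball are tangent when their centers are at distance $1$.

The {\it cell} of an odd point $z$ consists of the balls at $z$ and $z\pm e_i$. The {\it star} of an even point $x$ is the union of the cells of the points $x\pm e_i$. A set $X$ of even points is {\it connected} if any two of its points are joined in $X$ by steps along roots. Let $\BB(X)$ be the union of the stars of the points of $X$. Let $W(X)$ be generated by the inversions in these balls, and let $W^+(X)$ be its subgroup of even words.

We write $\g_+=\g$ and $\g_-=\g\otimes\sgn$. An element of $\g_+$ is fixed by $J_B$ if and only if it kills $w_B$. An element of $\g_-$ is fixed by $J_B$ if and only if it vanishes on $w_B^\perp$ as an alternating form. Hence
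\begin{equation}\label{inv}
\begin{gathered}
\text{if vectors $w_B$ span a subspace of codimension at most one,}\\
\text{then the $J_B$ have no common nonzero fixed vector in $\g_\pm$.}
\end{gathered}
\end{equation}
In particular $W^+(X)$ has no nonzero fixed vector in $\g$.

\begin{lem}\label{rigid}
Let $X$ be connected. A cocycle of $W(X)$ with values in $\g_\pm$ is a coboundary if it is a coboundary on $\la J_B,J_{B'}\ra$ for all tangent $B,B'\in\BB(X)$. Consequently $W^+(X)$ is rigid relative to the elements $J_BJ_{B'}$.
\end{lem}

\begin{proof}
The last statement follows from the first by Shapiro's lemma, because the module induced from $\g$ is $\g_+\oplus\g_-$. Stars of points which differ by a root share a cell, and the vectors of a cell span $V$. By \eqref{inv} it suffices to treat the star of $0$.

{\it Coefficients in $\g_-$.} A cocycle amounts to a family of alternating forms on the hyperplanes $w_B^\perp$. By assumption the forms of tangent balls agree on $w_B^\perp\cap w_{B'}^\perp$. We must show that they are restrictions of one form on $V$.

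Three or more pairwise tangent balls have linearly independent vectors, since their Gram matrix is nonsingular. Taking the $w_B^\perp$ as coordinate hyperplanes, we see that the forms of such a clique extend to $V$, and that the extension is unique. So cliques with three common balls have the same extension. A cell is covered by the cliques $\{z,z\pm e_1,\dots,z\pm e_d\}$, and changing one sign leaves $d\ge3$ common balls. Finally, let $z=\pm e_i$ and $z'=\pm e_j$, with $i,j,k$ distinct. The clique $\{0,z+z',z+e_k,z'+e_k\}$ has three balls in common with the cell of $z$ and three with the cell of $z'$. Thus all the extensions agree.

{\it Coefficients in $\g_+$.} A cocycle amounts to a family of vectors $\dot w_B\perp w_B$. It is a coboundary if and only if $\dot w_B=Yw_B$ for some $Y\in\g$. By assumption
$$\Phi(B,B')=\la\dot w_B,w_{B'}\ra+\la w_B,\dot w_{B'}\ra$$
vanishes for tangent pairs. Extend $\Phi$ bilinearly to formal sums of balls. It vanishes on any two formal sums whose vectors add up to zero.

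In the cell of $z$, let $\sigma_i$ be the formal sum of the balls at $z\pm e_i$. Its vector does not depend on $i$. For distinct $i,j,k$ we obtain
$$0=\Phi(\sigma_i-\sigma_j,\sigma_i-\sigma_k)=2\Phi(z+e_i,z-e_i).$$
So $\Phi$ vanishes on the whole cell. As its vectors span $V$, there is $Y_z\in\g$ with $\dot w=Y_zw$ on the cell.

It remains to show that the $Y_z$, $z=\pm e_i$, coincide. We drop the common factor $\sqrt2$ and identify $x\in\R^d$ with $(x,0,0)$. Then $w_0=(0,1,-1/2)$, and $w_v=o+v$ for a root $v$, where $o=(0,1,3/2)$. For $j\ne i$,
$$Y_{e_i}(o+e_i)+Y_{-e_i}(o-e_i)=\tfrac12\textstyle\sum\dot w_{\pm e_i\pm e_j},$$
so the left side does not depend on $i$. Hence there is a linear map $L$ with $Lw_0=\dot w_0$ and $L(o+z)=Y_z(o+z)$ for all $z$. It follows that
$$\dot w_v-Lw_v=\ep\ep't_{ij}\quad\text{for }v=\ep e_i+\ep'e_j,$$
where $\ep,\ep'$ are signs and $t_{ij}=t_{ji}\in V$. Thus for $z=\ep e_i$, the map $Y_z-L$ kills $w_0$ and $o+z$, and sends $e_j$ to $\ep t_{ij}$ for $j\ne i$.

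Put $\Psi(a,b)=\la La,b\ra+\la a,Lb\ra$. Since $Y_z$ is skew, for $j,k\ne i$ and both signs $\ep$ we have
$$\Psi(e_j,e_k)+\ep\big(\la t_{ij},e_k\ra+\la t_{ik},e_j\ra\big)=0.$$
So both terms vanish. As $d\ge3$, we get $\Psi(e_j,e_k)=0$ for all $j,k$. Also $\Psi$ vanishes on the span of $w_0$ and $o+z$, for each $z$. Together these give $\Psi=0$.

Therefore $Y_z-L$ is skew, and $t_{ij}$ is orthogonal to $w_0$, $o$, $e_i$ and $e_j$. For distinct $i,j,k$, the number $\la t_{ij},e_k\ra$ is symmetric in $i,j$ and antisymmetric in $j,k$, so it is zero. Hence $t_{ij}=0$. The skew map $Y_z-L$ now has rank at most one, and so $Y_z=L$.
\end{proof}

\section{Traps and amplifiers}

\subsection{Traps}
We arrange a rigid cluster of balls so that it interlocks with its own translate.

\begin{thm}\label{trap}
There are a function group $K=E*\la g\ra$, with $E$ free of finite rank at least two and $g$ a clean translation, a finite set $\Pi\subset E$ of clean elements, and a constant $C>0$, such that
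$$|y_g(\rho)|\le C\max_{p\in\Pi}|y_p(\rho)|$$
for every discrete faithful representation $\rho$ of $K$ near the inclusion. If $d$ is odd, $K$ is orientation preserving.
\end{thm}

\begin{proof}
{\it Step 1: the configuration.} The functionals $Y\mapsto Y(\eta)\cdot v$ on vector fields, with $\eta\in\R^d$ and $v$ a root, span $\g^*$ and are closed under change of sign. So finitely many of them, given by pairs $(\eta_j,v_j)$, {\it positively span} $\g^*$: each $Y\ne0$ makes one of them negative. This condition is open in the $\eta_j$ and invariant under dilation. We may thus assume that the $\eta_j$ are far apart.

Let $Q_j,Q_j'$ be the balls of radius $1/\sqrt2$ centered at $\eta_j\mp v_j/2$. They are tangent at $\eta_j$. Let $g$ be a translation so long that all the pairs $g^k(Q_j\cup Q_j')$ are disjoint. The {\it poles} of a ball are the $2d$ boundary points in the directions $\pm e_i$ from its center. Since $d\ge3$, there is a finite polygonal tree with the following properties. It is disjoint from its nontrivial $g$-translates. Its leaves are the poles of all the $Q_j$ and $g^{-1}Q_j'$, where it arrives radially. It has no other point in the balls $g^kQ_j$, $g^kQ_j'$.

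Take a large solution of Pell's equation $m^2+1=2m'^2$. Magnify the configuration by $m$, and move it by a bounded amount, keeping the notation. We can arrange that $g$ is the translation by an even vector, and that $Q_j,Q_j'$ have radius $m/\sqrt2$ and centers $z_j$, $z_j+mv_j$, where the points $z_j\pm m'e_i$ are even. For large $m$ the new points of tangency $\eta_j$ still give positively spanning functionals.

If $z$ is the center of $Q_j$ or $g^{-1}Q_j'$, we call the even balls at $z\pm m'e_i$ its {\it tips}. By Pell's equation their boundaries are orthogonal to the boundary of that ball. Choose a finite connected set $X$ of even points within bounded distance of the magnified tree, as follows. Near the tip at $t=z+\ep m'e_i$, the set $X$ contains $t+2\ep e_i$, and its other points satisfy $\ep(x_i-t_i)\ge3$. For large $m$, the cluster $\BB=\BB(X)$ contains all the tips and has no ball in common with $g^k\BB$ for $k\ne0$. Each tip meets only its own large ball, and the other balls of $\BB$ miss all the $g^kQ_j$, $g^kQ_j'$.

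{\it Step 2: the group.} Put
$$\omega_j(x)=2\eta_j-J_{Q_j}(x),\qquad a_j=g^{-1}\omega_j.$$
The map $\omega_j$ takes the exterior of $Q_j$ onto the interior of $Q_j'$, and $a_j$ takes the tips of $Q_j$ to the tips of $g^{-1}Q_j'$. Let $D$ be the closed common exterior of all $g^kQ_j$, $g^kQ_j'$. By the ping-pong argument, $g$ and the $\omega_j$ freely generate a function group $S$ in which $g$ is clean. Its component $\Omega_0$ is the union of the translates of $D$ minus $\infty$ and the points $g^k\eta_j$.

A tip $B$ of $Q_j$ is the union of $B\cap D$ and $\omega_j^{-1}(\omega_jB\cap D)$. It follows that the only balls of $S\BB$ which meet $\intr D$ are those of $\la g\ra\BB$. So $S\BB$ is a packing in $\Omega_0$, and the only identifications between balls of $\BB$ are those of tips by the $a_j$. By Lemma \ref{mirror} we obtain a function group $\tilde E*\la g\ra$, where $\tilde E$ is generated by $W(X)$ and the $a_j$.

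Let $E$ be the kernel of $\sgn$ on $\tilde E$. It is free of finite rank and contains the $a_j$. Put $K=E*\la g\ra$, and let $\Pi$ consist of the $J_BJ_{B'}$ for tangent $B,B'\in\BB$. If $d$ is odd, the $\omega_j$ preserve orientation, and hence so does $K$.

We claim that $E$ is rigid relative to $\Pi$. By Shapiro's lemma and Lemma \ref{rigid}, it suffices to consider a cocycle $u$ of $\tilde E$ in $\g_\pm$ which vanishes on $W(X)$. For a tip $B$ of $Q_j$, the relation $a_jJ_Ba_j^{-1}=J_{a_jB}$ shows that $J_{a_jB}$ fixes $u(a_j)$. The vectors of these $2d$ tips span a hyperplane, so $u(a_j)=0$ by \eqref{inv}. This proves the claim.

{\it Step 3: the inequality.} Conjugated by an inversion centered at $\eta_j$, the map $\omega_j$ becomes a translation along $v_j$ composed with $-1$ on $v_j^\perp$. So it is screw parabolic. On $V$ it has the eigenvalue $-1$ with multiplicity $d-1$, and a unipotent block of signature $(2,1)$.

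For $\gamma$ near $\omega_j$, let $V_\gamma$ be the invariant $3$-dimensional subspace belonging to the eigenvalues near $1$. The function $h(\gamma)=\tr(\gamma|V_\gamma)-3$ is analytic. If $h(\gamma)<0$, then $\gamma|V_\gamma$ is an elliptic element of $SO_0(2,1)$, and so $\gamma$ is elliptic.

Let $\pi$ be the orthogonal projection to $V_{\omega_j}$, and write $\omega_j\pi=\pi+N+N^2/2$ with $N\in\g$ nilpotent. Since $\pi$ and $N^2$ are self-adjoint,
$$h(e^Y\omega_j)=\tr(YN)+O(|Y|^2)\qquad(Y\in\g).$$
The nonzero functional $\tr(YN)$ vanishes on the fields which vanish at $\eta_j$, and is invariant under the orthogonal maps fixing the line $\eta_j+\R v_j$. So it equals $\kappa\,Y(\eta_j)\cdot v_j$ with $\kappa\ne0$. The constant $\kappa$ is independent of $j$, because the configurations $(Q_j,Q_j')$ are congruent.

Let $\rho$ be discrete, faithful and near the inclusion, and put $\mu=\max_{p\in\Pi}|y_p(\rho)|$. By Lemma \ref{slice} and \eqref{conj}, we may assume that $\rho(a_j)$ is within $O(\mu)$ of $a_j$. Write $\rho(g)=e^Yg$. The element $\rho(\omega_j)=\rho(g)\rho(a_j)$ is not elliptic, so
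$$0\le\kappa\,Y(\eta_j)\cdot v_j+O(\mu)+O(|Y|^2)\quad\text{for all }j.$$
By positive spanning, the first term is at most $-c|Y|$ for some $j$, with a constant $c>0$. Hence $|Y|=O(\mu)$, and the theorem follows.
\end{proof}

\subsection{Amplifiers}
Let $\Theta\cong\Z^d$ be generated by the translations $\theta_i=T_{2e_i}$, and put $c=\theta_1$. The following fact is well known (cf.\ \cite{GR}).

\begin{lem}\label{liouville}
Every cocycle $b:\Theta\to\g$ satisfies $b(c)\in(1-c)\cdot\g$.
\end{lem}

\begin{proof}
On vector fields, $1-\theta_i=\bd_iM_i$, where $M_i$ is an invertible polynomial in $\bd_i$. The fields $Y_i=M_i^{-1}b(\theta_i)\in\g$ satisfy $\bd_jY_i=\bd_iY_j$. So $Y_i=\bd_iY$ for a polynomial field $Y$. The trace-free symmetric part of the derivative of $Y$ is a constant matrix $A$. Thus $Y-Ax$ is conformal, and belongs to $\g$ by Liouville's theorem, since $d\ge3$. Hence $Y_1=\bd_1(Y-Ax)+Ae_1$ lies in $\bd_1\g=(1-c)\cdot\g$, and so does $b(c)$.
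\end{proof}

\begin{thm}\label{amp}
For every $\ep>0$ there are an orientation preserving free function group $A$, a clean element $c$ belonging to a basis of $A$, and a finite set $\Pi_A\subset A$ of clean elements, such that, for suitable frames,
$$|y_c(\rho)|\le\ep\max_{q\in\Pi_A}|y_q(\rho)|$$
for every representation $\rho$ of $A$ near the inclusion.
\end{thm}

\begin{proof}
Let $X_L$ be the set of even points with $|x_i|\le2L+4$ for all $i\ge2$, where $L$ is a positive integer. Put $A=W^+(X_L)\rtimes\la c\ra$. By Lemma \ref{mirror} and the Kurosh theorem, $A$ is a free function group, and $c$ is a clean element of a basis. Choose frames of the elements $J_BJ_{B'}$, for ordered tangent pairs of the whole packing, equivariantly under $\Theta$. Let $\Pi_A$ consist of those coming from $\BB(X_L)$, one pair from each $\la c\ra$-orbit.

By Lemma \ref{rigid}, a cocycle of $A$ with $y_q(u)=0$ for all $q\in\Pi_A$ can be changed by a coboundary so as to vanish on $W^+(X_L)$. Then $u(c)$ is fixed by $W^+(X_L)$, and so is zero. Thus $A$ is rigid relative to $\Pi_A$. By Lemma \ref{slice}, it suffices to prove that
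\begin{equation}\label{gain}
\max_{q\in\Pi_A}|y_q(u)|\le1\quad\Longrightarrow\quad|y_c(u)|=O(1/L).
\end{equation}
Below, all bounds are independent of $u$, $L$ and $\theta$.

Let $H_0=W^+(\{0\})$, and let $H=W^+(X)$, where $X$ is the set of even points of $[-2,2]^d$. Then $\theta_i^{\pm1}H_0\theta_i^{\mp1}\subset H$. Let $\theta=T_{2x}$ with $x\in\Z^d$ and $|x_i|\le L+1$. Then $\theta H\theta^{-1}\subset A$. Apply Lemma \ref{rigid} to the fixed group $H$. We obtain $Y_\theta\in\g$ such that, with $u_\theta=u-\delta Y_\theta$, the vector $\theta^{-1}\cdot u_\theta(\theta h\theta^{-1})$ is bounded for each $h\in H$. Put
$$\beta_1(\theta)=\theta^{-1}\cdot u_\theta(c),\qquad
\beta_i(\theta)=\theta^{-1}\cdot(Y_{\theta\theta_i}-Y_\theta)\quad(i\ge2).$$
These vectors are bounded. For $i\ge2$, compare $u_\theta$ and $u_{\theta\theta_i}$ on $\theta H_0\theta^{-1}$. For $i=1$, use the identity
$$u_\theta(chc^{-1})=c\cdot u_\theta(h)+(1-chc^{-1})\cdot u_\theta(c),\qquad h\in\theta H_0\theta^{-1}.$$
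In both cases we use that the finitely generated group $H_0$ has no nonzero fixed vector. From the definitions, for $i,j\ge2$,
\begin{gather*}
\beta_1(\theta)-\theta_i\cdot\beta_1(\theta\theta_i)=(1-\theta_1)\cdot\beta_i(\theta),\\
\beta_i(\theta)-\theta_j\cdot\beta_i(\theta\theta_j)=\beta_j(\theta)-\theta_i\cdot\beta_j(\theta\theta_i).
\end{gather*}
Let $b_i$ be the average of $\beta_i(T_{2x})$ over the integer points $x$ of $\{0\}\times[-L,L]^{d-1}$. Then
$$(1-\theta_j)\cdot b_i=(1-\theta_i)\cdot b_j+O(1/L)\quad\text{for all }i,j.$$
So $(b_i)$ is within $O(1/L)$ of a cocycle of $\Theta$. By Lemma \ref{liouville}, the class of $b_1$ in $\g/(1-c)\cdot\g$ is $O(1/L)$. On the other hand, the class of $\beta_1(\theta)$ is $\theta^{-1}\cdot[u(c)]$. By \eqref{affine} and the symmetry of the box, its average is $[u(c)]$. This proves \eqref{gain}.
\end{proof}

\section{Replication}

The aim of this section is to prove the following theorem.

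\begin{thm}\label{repl}
Let $K=E*\la g\ra$ be a function group, where $E$ is free of rank at least two and $g$ is a translation. Then there is a group $\hat E\supset E$ with the following properties.
\begin{enumerate}
\item $\hat E$ and $g$ generate a function group $\hat K\cong\hat E*\la g\ra$, in which the clean elements of $K$ are clean. It is orientation preserving if $K$ is.
\item There is a nontrivial homomorphism $\psi:\hat E\to\Z$ which vanishes on $E$ and whose kernel is free of finite rank.
\end{enumerate}
\end{thm}

We will draw a graph in $\Omega_0(K)/K$, replace it by tangent balls, and attach a fibered $3$-dimensional lattice to each ball. Note that $\Omega_0(K)\subset\R^d$.

\subsection{Chains of balls}
A {\it chain} from $\xi_0$ to $\xi_l$ is a sequence of closed Euclidean balls $B_1,\dots,B_l$ such that $B_i$ and $B_{i+1}$ are tangent at $\xi_i$, the other pairs are disjoint, $\xi_0\in\bd B_1$ and $\xi_l\in\bd B_l$. Let $\nu_i$ be the unit normal at $\xi_i$ pointing forward, and let $R_i$ be the linear reflection in $(\xi_i-\xi_{i-1})^\perp$. On $\nu_{i-1}^\perp$, the map $R_i$ is the parallel transport on the unit sphere from $\nu_{i-1}$ to $\nu_i$.

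\begin{lem}\label{chain}
Let $\alpha$ be an embedded polygonal arc with initial and final directions $\nu,\nu'$. In any neighborhood of $\alpha$ there is a chain of arbitrarily small balls joining its endpoints, whose balls near the endpoints have diameters on $\alpha$. We may prescribe arbitrarily the parity of $l$, the orientation preserving isometry $R_l\cdots R_1:\nu^\perp\to\nu'^\perp$, and the positive number $\prod_i|\xi_i-\xi_{i-1}|^{(-1)^i}$.
\end{lem}

\begin{proof}
Cut the corners of $\alpha$ so that it turns by less than $\pi/3$ at each vertex. Center a ball of radius $\delta$ at each interior vertex. Fill the rest of the edges with balls of radius at most $\delta$ having diameters on them. For small $\delta$ this is a chain, and $R_l\cdots R_1$ is the parallel transport along the spherical polygon traced by the directions of the edges.

A small spherical triangle has as holonomy any small rotation of a given $2$-plane. So every element of $SO(d-1)$ is the holonomy of a closed spherical polygon which stays near its base point. An arc whose directions trace this polygon is a graph over a line. It can be brought back to that line by one more edge in a nearby direction, which adds no holonomy. Inserting a small copy of this arc into an edge of $\alpha$, before choosing $\delta$, gives the prescribed isometry.

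Finally, splitting a ball on an edge into two changes the parity. Varying the ratio of the two new diameters multiplies the product by an arbitrary positive number.
\end{proof}

\subsection{Marked balls}
Let $\C=\R e_1+\R e_2$ and $B_*=\{x_d\le0\}\cup\{\infty\}$. The group $\PSL_2(\C)$ acts on $\hR^d$ by Poincar\'e extension and preserves $B_*$. Let $\OO$ be the ring of Eisenstein integers. The figure-eight knot group is a subgroup $\Delta$ of index $12$ in $\PSL_2(\OO)$ \cite{Ri}. The manifold $\HH^3/\Delta$ has one cusp and fibers over the circle, and the fibration induces the abelianization $\psi:\Delta\to\Z$. Choose $\lambda_0=1,\lambda_1,\lambda_2\in\Delta$ which send $\infty$ to $\infty,0,1$.

A {\it marking} of a Euclidean ball $B$ is an element $h\in G$ with $hB_*=B$. Write
$$h\lambda_i(x)=\xi+LJ(x-x_0),$$
with $L$ a linear similarity. The $i$-th {\it port} of $B$ is the pair $(\xi,\ell)$, where $\ell=L|_\C$. Thus $\xi\in\bd B$, and $\ell$ is a conformal linear embedding of $\C$ in the tangent space of $\bd B$ at $\xi$. For $b\in\C$, the transformation
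\begin{equation}\label{port}
(h\lambda_i)T_b(h\lambda_i)^{-1}=T_\xi\,J\,T_{\ell(b)/|\ell|^2}\,J\,T_{-\xi}
\end{equation}
depends only on the port; here $|\ell|$ is the scaling factor.

By composing $h$ with similarities of $\R^{d-1}$, we can prescribe the $0$-th port $(\xi,\ell)$ and the point $\xi'\ne\xi$ of the first port $(\xi',\ell')$. The lower left entry of $\lambda_1$ is a unit. So differentiating $h$ at $0$ gives
$$\ell'=|\xi-\xi'|^2\,|\ell|^{-2}\,R\circ\ell\circ\iota,$$
where $R$ is the reflection in $(\xi-\xi')^\perp$ and $\iota$ is a fixed reflection of $\C$.

Thus, starting from a given port at $\xi_0$, we can mark the balls of a chain so that consecutive balls have the same port at $\xi_i$. By Lemma \ref{chain}, the chain can be chosen so that the last port is also prescribed. For $d=3$ we use the parity of $l$ to match orientations.

\subsection{Proof of Theorem \ref{repl}}
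{\it Step 1: a forest of balls.} Take a finite trivalent graph with fundamental group $E$. The connected manifold $\Omega_0/K$ has dimension at least three. So we can embed the graph in it, inducing the inclusion $E\to K$. The preimage in $\Omega_0$ is a forest. Replace each vertex by a small marked ball, and each edge by a marked chain joining two ports, equivariantly under $K$.

We obtain a $K$-invariant packing of marked balls $(B_v,h_v)$ in $\Omega_0$, on which $K$ acts freely with finitely many orbits. Its tangency graph is a forest, whose components are the translates of one tree with stabilizer $E$. For an edge $e$ of this forest, the two balls have a common port at their point of tangency $\xi_e$.

Let $N$ be a large multiple of $12!$, and let $\Delta_N$ consist of the elements of $\Delta$ congruent to the identity modulo $N$. This subgroup is normal in $\Delta$, the stabilizer of $\infty$ in it is $\{T_b:b\in N\OO\}$, and the points $\infty,0,1$ are inequivalent under it. Put $\Delta_v=h_v\Delta_Nh_v^{-1}$. By \eqref{port}, the groups at the two ends of an edge $e$ have the same stabilizer $P_e\cong\Z^2$ of $\xi_e$.

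{\it Step 2: the ping-pong sets.} The following choices are $K$-equivariant and independent of $N$. The exterior $\HH_v$ of $B_v$ is a model of $\HH^d$. For each edge $e$, choose a round sphere tangent to both balls at $\xi_e$ and separating them. For $v\in e$, let $H_{v,e}$ be the closed ball which it bounds and which does not contain $B_v$. This is a horoball of $\HH_v$, together with its base point.

Choose slightly larger open balls $O_v\supset B_v$ in $\Omega_0$, whose closures meet only for adjacent vertices. Their union is a regular neighborhood of the forest of balls. So, with $D=\hR^d\sm\bigcup O_v$, the set $\Omega_0\cap\intr D$ is connected. The set $C_v=\hR^d\sm O_v$ is a large compact ball of $\HH_v$. We may assume that the horoballs $H_{v,e}$, $e\ni v$, meet one another only in $\intr C_v$. Put
$$Y_v=C_v\cup\bigcup_{e\ni v}H_{v,e},\qquad Z_v=\hR^d\sm Y_v\subset O_v.$$
For $e=\{v,v'\}$, let $Z_e\subset O_v\cap O_{v'}$ be a small ball around $\xi_e$. The sets $Z_v$ are pairwise disjoint, so are the sets $Z_e$, and $Z_v\cap Z_e=\emptyset$ if $v\notin e$.

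For large $N$, every nontrivial element of $P_e$ maps the complement of $Z_e$ into $Z_e$. We claim that also, for $\gamma\in\Delta_v$ and $e,e'\ni v$,
\begin{equation}\label{sparse}
\begin{aligned}
\gamma C_v\cap C_v\ne\emptyset&\ \Longrightarrow\ \gamma=1,\\
\gamma H_{v,e}\cap C_v\ne\emptyset&\ \Longrightarrow\ \gamma\in P_e,\\
\gamma H_{v,e'}\cap H_{v,e}\ne\emptyset&\ \Longrightarrow\ \gamma\in P_eP_{e'}.
\end{aligned}
\end{equation}
To see this, conjugate by $h_v$ and lift $\gamma$ to a matrix congruent to $1$ modulo $N$. Let $f_e,f_{e'}\in\OO^2$ be primitive vectors representing the ports. In the three cases $\gamma$, $\gamma f_e$ and $\det(f_e,\gamma f_{e'})$, respectively, are bounded independently of $N$. For large $N$ they must equal $1$, $f_e$ and $\det(f_e,f_{e'})$. This proves the claim, except in the last case with $e\ne e'$.

In that case $f_e,f_{e'}$ is a basis of $\OO^2$, because the ports are among $\infty,0,1$. Hence $\gamma f_{e'}=f_{e'}+bf_e$ with $b\in N\OO$. Some element of $P_e$ has the same effect on $f_{e'}$, and so $\gamma\in P_eP_{e'}$.

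{\it Step 3: discreteness.} Let $\NN$ be the abstract free product of all the $\Delta_v$, amalgamated along the $P_e$. An {\it edge letter} is a nontrivial element of some $P_e$. A {\it vertex letter} is an element of some $\Delta_v$ which lies in no $P_eP_{e'}$ with $e,e'\ni v$. By Step 2, each letter maps the complement of its set $Z_e$ or $Z_v$ into that set.

Write a nontrivial element of $\NN$ as a product of letters, minimizing first the number of vertex letters and then the length. Two adjacent letters cannot belong to the same edge, to the same vertex, or to an incident edge and vertex. So their sets are disjoint. It follows that the element maps $D$ into the set of its leftmost letter, and hence off $D$.

Since $D$ is $K$-invariant, $\NN\rtimes K$ maps isomorphically onto a Kleinian group $\hat K$, and $\Omega_0\cap\intr D\subset\Omega(\hat K)$. By Lemma \ref{deep}, every clean element of $K$ has a cusp region in $D$.

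Let $\NN_0\subset\NN$ correspond to the tree stabilized by $E$, and put $\hat E=\NN_0\rtimes E$. The group $\NN$ is the free product of the conjugates of $\NN_0$ indexed by $K/E$. Hence
$$\hat K\cong\hat E*_EK=\hat E*\la g\ra.$$

{\it Step 4: the invariant component.} The component of $\Omega(\hat K)$ containing $\Omega_0\cap\intr D$ is $K$-invariant. We show that each $\Delta_v$ preserves it. Take $x\in\Omega_0\cap\intr D$. By removing the leftmost letters which lie in $\Delta_v$, we can write each point of $\hat Kx$ as $\gamma x'$, with $\gamma\in\Delta_v$ and
$$x'\in Y_v\cap\Big(Kx\cup\bigcup_{v'\ne v}O_{v'}\Big).$$
So the $\Delta_v$-invariant open set $\HH_v\sm\Delta_vY_v$ lies in $\Omega(\hat K)$.

This set is connected. Indeed, by \eqref{sparse}, the boundary of each component of $\Delta_vY_v$ consists of spheres and horospheres with disjoint caps removed, glued along the boundaries of the caps. It is connected because $d-1\ge2$, and so paths can be rerouted along it.

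Finally, take a point of $\bd O_v$ outside the $H_{v,e}$ and outside the closures of the other $O_{v'}$. By \eqref{sparse} it is not an accumulation point of $\hat Kx$. A neighborhood of it joins $\intr D$ to $\HH_v\sm\Delta_vY_v$. This proves (1).

{\it Step 5: the fibration.} The group $\hat E$ is the fundamental group of a finite graph of groups, with vertex groups $\Delta_v$ and edge groups $P_e$. Transport $\psi$ to each $\Delta_v$ by $h_v$. By \eqref{port}, the two definitions on $P_e$ agree, and they are nonzero there. Extend $\psi$ to $\hat E$ by letting it vanish on $E$.

Since $\psi(P_e)\ne0$, the kernel acts on the Bass--Serre tree with finite quotient. Its vertex groups are the groups of the compact fiber surfaces of $\HH^3/\Delta_N$. Its edge groups are the groups of boundary circles, and different edges at a vertex use different circles. So the kernel is the fundamental group of a compact surface. This surface has nonempty boundary, because each ball of a chain has an unused port. Thus the kernel is free of finite rank. \qed

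\section{Free groups}

\subsection{Tying cusps}
Let $\Gamma$ be a free function group, and let $c,c'$ be two clean elements of a basis. Let $p$ be a clean element of the subgroup generated by the other basis elements. Denote the frames by $k_c,k_{c'},k_p$. Applying Lemma \ref{comb}(2) twice, we adjoin
$$s=k_cT_xk_p^{-1}\quad\text{and}\quad s'=k_{c'}T_{-\lambda x}k_p^{-1},$$
with $|x|$ and then $\lambda>0$ large. Then $c=sps^{-1}$ and $c'=s'ps'^{-1}$. The new function group is again free, with $s,s'$ replacing $c,c'$ in the basis. We say that $p$ has been {\it tied} to $c$ and $c'$.

\begin{lem}\label{tie}
For every representation $\rho$ of the new group near the inclusion,
$$|y_p(\rho)|\le2\max\{|y_c(\rho)|,|y_{c'}(\rho)|\}.$$
\end{lem}

\begin{proof}
By \eqref{conj}, we have $y_c=T_x\cdot y_p+o(|y_p|)$ and $y_{c'}=T_{-\lambda x}\cdot y_p+o(|y_p|)$. By \eqref{affine},
$$\frac{\lambda y_c+y_{c'}}{\lambda+1}=y_p+o(|y_p|).\qedhere$$
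\end{proof}

\subsection{Closing the cycle}
We can now prove Theorem \ref{main1} in a more precise form.

\begin{thm}\label{free}
For every sufficiently large $k$ there are a free function group $F$ of rank $k$, orientation preserving if $d$ is odd, and elements $p_j\in F$, $j\in\Z$, with the following properties.
\begin{enumerate}
\item For $i\ne j$, no nontrivial power of $p_i$ is conjugate in $F$ to a power of $p_j$.
\item There is a neighborhood of the inclusion such that, for every discrete faithful $\rho$ in it, all the $\rho(p_j)$ are pure parabolic.
\end{enumerate}
\end{thm}

\begin{proof}
Let $K=E*\la g\ra$, $\Pi$ and $C$ be as in Theorem \ref{trap}. Let $\hat E$ and $\psi$ be as in Theorem \ref{repl}. Put $F_0=\ker\psi$, and take $t\in\hat E$ with $\psi(t)\ne0$. For $p\in\Pi$ and $j\in\Z$, put
$$p_j=t^jpt^{-j}\in F_0,\qquad g_j=t^jgt^{-j},$$
with the frames transported by $t^j$. These elements are clean in $\hat K$. The $t^j$ lie in distinct cosets of $F_0$, so $F_0$ and the $g_j$ generate the free product of $F_0$ and the groups $\la g_j\ra$.

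{\it Choice of constants.} The ring of real analytic germs at the inclusion on the manifold $\Hom(F_0,G)$ is a Noetherian local ring. Let $\mathfrak m$ be its maximal ideal. Let $I$ be the ideal generated by the coordinates of all the $y_{p_j}$, for $p\in\Pi$ and $j\in\Z$. Put $r=\dim I/\mathfrak mI$.

Fix $\ep>0$ with $8rC\ep<1$, and let $A$, $c$, $\Pi_A$ be given by Theorem \ref{amp}. Then choose $M$ so large that:
\begin{itemize}
\item[(a)] the coordinates of the $y_{p_j}$ with $|j|\le M$ generate $I$;
\item[(b)] the equations $(\rho(p_j)-1)^3=0$ for $p\in\Pi$, $|j|\le M$, imply the same equations for all $j$;
\item[(c)] $2M+1\ge4r|\Pi_A|$.
\end{itemize}
Condition (b) can be met by Hilbert's basis theorem, since these equations are polynomial in the matrix entries of the images of a basis of $F_0$. Put
$$\mu(\rho)=\max\{|y_{p_j}(\rho)|:p\in\Pi,\ |j|\le M\}.$$

Among the finitely many generators in (a), choose $f_1,\dots,f_r$ whose classes in $I/\mathfrak mI$ have the largest determinant in absolute value. By Cramer's rule, every generator in (a) is congruent modulo $\mathfrak mI$ to $\sum c_\alpha f_\alpha$ with $|c_\alpha|\le1$. (This is the usual construction of an Auerbach basis.) Each element of $\mathfrak mI$ is $o(\mu)$. So if $f_\alpha$ is a coordinate of $y_{p^\alpha}$, where $p^\alpha$ is one of the elements $p_j$, then near the inclusion
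\begin{equation}\label{auer}
\mu(\rho)\le2r\max_{1\le\alpha\le r}|y_{p^\alpha}(\rho)|.
\end{equation}
The factor $2r$ does not depend on $M$.

{\it The group.} Start with the function group generated by $F_0$ and the $g_j$, $|j|\le M$. By Lemma \ref{comb}(1), form its free product with $2r$ conjugates of $A$. First tie each $p^\alpha$ to the elements $c$ of two of these conjugates, using each conjugate once. Then tie each element of $\Pi_A$, in each conjugate, to two of the $g_j$, using each $g_j$ at most once. This is possible by (c). At every stage, the element being tied lies in the subgroup generated by the basis elements other than its two targets.

We obtain a free function group $F$ with $F_0$ as a free factor. By Lemma \ref{comb}(1) we can increase its rank arbitrarily. If $d$ is odd, all the generators preserve orientation.

{\it Proof of $(2)$.} Let $\rho$ be discrete, faithful and sufficiently near the inclusion. Theorem \ref{trap}, applied to the subgroups $t^jKt^{-j}\subset F$, gives $|y_{g_j}|\le C\mu$ for $|j|\le M$. By Lemma \ref{tie}, $|y_q|\le2C\mu$ for all $q$ in the copies of $\Pi_A$. By Theorem \ref{amp}, $|y_c|\le2C\ep\mu$ for all the copies of $c$. By Lemma \ref{tie} again, $|y_{p^\alpha}|\le4C\ep\mu$ for all $\alpha$. Finally, \eqref{auer} gives
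$$\mu\le8rC\ep\,\mu.$$
Hence $\mu=0$. So $\rho(p_j)$ is pure parabolic for $|j|\le M$. By (b), $\rho(p_j)$ is unipotent for every $j$. It is nontrivial because $\rho$ is faithful, and so it is pure parabolic.

{\it Proof of $(1)$.} Fix one $p\in\Pi$. Since $F_0$ is a retract of $F$, it suffices to consider conjugation by $\gamma\in F_0$. If $\gamma$ conjugates a nontrivial power of $p_i$ to a power of $p_j$, then $t^{-j}\gamma t^i$ fixes the fixed point of $p$. As $p$ is clean in $\hat K$, this element lies in $\la p\ra$. Applying $\psi$, we get $i=j$.
\end{proof}

Parabolic subgroups of a Kleinian group are virtually abelian, so those of $\rho(F)$ are cyclic. By (1) and (2), the $\rho(p_j)$ belong to pairwise distinct cusps. This proves Theorem \ref{main1}.

\section{Surface groups}

Theorem \ref{main2} is a consequence of the following result.

\begin{thm}\label{surface}
Every free function group $F$ of even rank $2h\ge2$ is a retract of a Kleinian group $\Gamma\supset F$ isomorphic to the fundamental group of a closed orientable surface. If $F$ is orientation preserving, so is $\Gamma$.
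\end{thm}

\begin{proof}
We may assume that $\Omega_0(F)\subset\R^d$. Let $a_1,b_1,\dots,a_h,b_h$ be a basis, and put $f=\prod[a_i,b_i]$. This map preserves orientation. Choose a polygonal arc in $\Omega_0$ from a point $\xi_0$ to $f(\xi_0)$ which projects to an embedded loop in $\Omega_0/F$, and whose final direction is the image of its initial direction $\nu$ under $Df$. By Lemma \ref{chain}, choose a chain $B_1,\dots,B_l$ along it with
$$R_l\cdots R_1=Df(\xi_0)/|Df(\xi_0)|\quad\text{on }\nu^\perp.$$
If the balls are small, their $F$-translates form a packing in $\Omega_0$, whose only points of tangency are the translates of $\xi_0,\dots,\xi_{l-1}$.

Let $\sigma_i$ be the composition of $J_{B_i}$ with the Euclidean reflection which exchanges $\xi_{i-1}$ and $\xi_i$. It is an orientation preserving involution, and exchanges the interior and the exterior of $B_i$. Its derivative at $\xi_{i-1}$ sends $\nu_{i-1}$ to $\nu_i$ and agrees with $R_i$ on $\nu_{i-1}^\perp$. So
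$$c=f^{-1}\sigma_l\cdots\sigma_1$$
fixes $\xi_0$, and its derivative there is a positive scalar. Conjugating $\sigma_1$ by a suitable loxodromic transformation without rotation which fixes $\xi_0$ and $\xi_1$, we make this scalar equal to $1$. As in Lemma \ref{mirror}, the group
$$\Gamma_1=\la F,\sigma_1,\dots,\sigma_l\ra\cong F*\Z_2*\dots*\Z_2$$
is a function group. In particular $c\ne1$, so $c$ is pure parabolic.

We check that $c$ is clean. For $0\le i<l$, let $D_i$ be a small neighborhood of $\xi_i$ in the closed exterior of the packing. Distinct interior points of these sets are inequivalent under $\Gamma_1$. Move $\xi_0$ to $\infty$. Outside a bounded set, the sets $\sigma_1\cdots\sigma_iD_i$ are consecutive parallel slabs, and their union is a fundamental slab for $c$. So their $\la c\ra$-translates cover the complement of a cylinder, which is then a cusp region.

Apply both parts of Lemma \ref{comb} to two copies of $\Gamma_1$. The resulting Kleinian group contains the double $\Gamma_1*_{\la c\ra}\Gamma_1$. This double is the fundamental group of a closed orientable $2$-orbifold with $2l$ cone points of order two. It retracts onto $\Gamma_1$, and hence onto $F$. Consider the homomorphism to $\Z_2$ which is trivial on both copies of $F$ and nontrivial on all the copies of the $\sigma_i$. Its kernel $\Gamma$ is a closed orientable surface group which contains $F$ and retracts onto it.
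\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Apply Theorem \ref{surface} to a group $F$ of even rank given by Theorem \ref{free}. A discrete faithful representation $\rho$ of $\Gamma$ near the inclusion restricts to such a representation of $F$. So all the $\rho(p_j)$ are parabolic. Since $F$ is a retract, nontrivial powers of distinct $p_j$ are not conjugate in $\Gamma$. Parabolic subgroups of $\rho(\Gamma)$ are cyclic, and therefore $\rho(\Gamma)$ has infinitely many cusps.
\end{proof}

\end{document}
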